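\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\si}{\sigma}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dist}{Dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

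\begin{document}

\title[Poles of algebraic isomonodromic deformations]
{How many poles can an algebraic isomonodromic deformation have?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Riemann--Hilbert problem, Schlesinger equations, algebraic
solutions, braid group orbits}

\begin{abstract}
A rank $r$ local system on a punctured sphere, with Zariski dense
projective monodromy and finite braid group orbit, will be shown to have at
most $r^C$ non-scalar local monodromies, where $C$ is an absolute constant.
Examples with $2r+2$ will be given. A form of the upper bound holds for
every monodromy group and in every genus.
\end{abstract}

\maketitle

\section{Introduction}

The most satisfying solutions of a Riemann--Hilbert problem are those which
can be written down algebraically for all positions of the poles at once.
For this the monodromy representation has to lie in a finite orbit of the
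braid group. A representation with finite image does so however many poles
there are. Here we will ask how many poles there can be when the monodromy
group is large.

In rank two the answer is known. With four poles one is looking for
algebraic solutions of Painlev\'e VI. Boalch \cite{Boa} classified the
tetrahedral and octahedral ones and found others whose monodromy is an
infinite triangle group, and Lisovyy and Tykhyy \cite{LT} later gave the
full classification. Tykhyy \cite{Tyk} treated five poles and conjectured
that Zariski dense monodromy allows at most six. This bound was proved for
pullbacks by Diarra \cite{Dia}, when some local monodromy has infinite order
by Lam, Landesman and Litt \cite{LLL}, and in general by Bronstein and Maret
\cite{BM}, using the list in \cite{LT}. (An unpublished rank two proof for
sufficiently many poles, by Deroin, Landesman, Litt and Tholozan, is
reported in \cite{BM}.)

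Much less is known in higher rank. There are results on special classes,
such as rigid local systems \cite{Katz}, tuples of Euclidean reflections
\cite{Mic}, and fixed points of the pure mapping class group with values in
$\mathrm{PU}(2,1)$ \cite{BLM}. On a surface of genus $g$, Landesman and Litt
\cite{LL} showed that a rank $r$ representation with finite orbit and
infinite image must have $g<r^2$, but this does not restrict the number of
punctures. As far as the author knows, no general bound on the number of
poles was known in any rank $r\ge3$.

We will prove that there is such a bound in every rank, and that it is
polynomial. If $n(r)$ is the largest possible number of poles, then
$$2r+2\ \le\ n(r)\ \le\ r^C$$
for an absolute constant $C$. Nothing is assumed about the local monodromies
except that they are not scalar, and no classification of finite orbits is
used. The lower bound is exact for $r=2$ and may be exact for all $r$. We
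have not been able to decide this. The exponent $C$ given by our proof is
large and we have not computed it.

\section{From Schlesinger to braids}\label{sn: braids}

The monodromy of a rank $r$ Fuchsian system
\begin{equation}\label{eq: system}
\frac{d}{dz}-\sum_{i=1}^n\frac{A_i}{z-a_i},\qquad \sum A_i=0,
\end{equation}
is a tuple $(M_1,\ldots,M_n)$ in $\GL_r(\IC)$ with product $1$, taken up to
overall conjugation. Schlesinger's equations say how to vary the $A_i$ with
the $a_i$ so as to keep it constant. The branching of their solutions is
governed by the braid group, whose generators act on adjacent entries by
\begin{equation}\label{eq: move}
(a,b)\mapsto(aba^{-1},a),\qquad\text{with inverse}\qquad
(a,b)\mapsto(b,b^{-1}ab).
\end{equation}
See Cousin \cite{Cou} for the precise correspondence between finite orbits
and algebraic isomonodromic deformations.

Let $n(r)$ be the supremum of the lengths of those tuples of non-scalar
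matrices in $\GL_r(\IC)$ which have product $1$, generate a Zariski dense
subgroup of $\PGL_r(\IC)$, and have finite braid orbit up to conjugation.

\begin{thm}\label{thm: sphere}
There is an absolute constant $C$ such that $2r+2\le n(r)\le r^C$ for all
$r\ge2$.
\end{thm}

Without the density one can create any number of poles, for instance by
tensoring with a representation having finite image. Such poles are not seen
by the semisimple part of the Lie algebra of the monodromy group. The
general statement is that this is true of all but $r^C$ of the poles.

\begin{thm}\label{thm: main}
There is an absolute constant $C$ with the following property. Let $\Sigma$
be a closed oriented surface of any genus with finitely many points removed,
and let $\rho:\pi_1(\Sigma)\to\GL_r(\IC)$ be a representation whose
conjugacy class has finite orbit under each Dehn twist. Let $\s$ be the Lie
algebra of the Zariski closure of the image of $\rho$, modulo its solvable
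radical. Then at most $r^C$ of the punctures have local monodromy acting
non-trivially on $\s$.
\end{thm}

The upper bound in Theorem \ref{thm: sphere} is the case of genus zero with
$\s=\mathfrak{sl}_r$.

\begin{rmk}
The hypothesis holds if the mapping class group orbit is finite, and also if
every simple closed curve has monodromy of finite order. Together with
\cite{LL}, Theorem \ref{thm: main} shows that for each $r\ge2$ only finitely
many surfaces carry a finite orbit with dense projective monodromy and
non-scalar local monodromies: one needs $g<r^2$ and $n\le r^C$.
\end{rmk}

We will work with tuples whose product is arbitrary. Write $T\sim T'$ if $T$
and $T'$ are related by the moves \eqref{eq: move}, with no overall
conjugation, and call them equivalent. A \emph{subproduct} of $T$ is the
product, in order, of a possibly empty subsequence. Any subsequence can be
moved unchanged to either end of $T$, at the price of conjugating the other
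entries.

Let $\s$ be a complex semisimple Lie algebra and let $\Inn(\s)$ be the
identity component of $\Aut(\s)$. Its centraliser in $\Aut(\s)$ is trivial.

\begin{defn}
A tuple $T$ in $\Aut(\s)$ is:

$\bullet$ \emph{dense} if the Zariski closure of the group it generates
contains $\Inn(\s)$;

$\bullet$ \emph{periodic} if, whenever $T\sim(S,S')$ and $P$ is the product
of the block $S$, there is $k\ge1$ such that $(P^kSP^{-k},S')$ is conjugate
to $(S,S')$ under $\Aut(\s)$.
\end{defn}

The map $(S,S')\mapsto(PSP^{-1},S')$ is the action of the Dehn twist about a
curve enclosing $S$. Periodicity passes to subsequences. It also passes from
$(S_1,\ldots,S_m)$ to the tuple of products of the blocks $S_i$, because each
move on the products lifts to a braid which permutes and conjugates whole
blocks.

The strategy is as follows. As in rank two (cf.\ \cite{DM,LT,BGMW}), Dehn
twists force many subproducts to have finite order, so their traces are
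algebraic integers. A theorem of Siegel prevents such traces from being
distributed like those of a compact simple group (section \ref{sn: traces}).
On the other hand, if the tuple is long, we can braid it so that a random
subproduct has very nearly that distribution, at most archimedean places at
once (sections \ref{sn: cut} and \ref{sn: avg}). All implied constants are
absolute, and all subalgebras contain $1$.

\section{Some solutions with $2r+2$ poles}\label{sn: examples}

In this section we will prove the lower bound. The ingredients are
classical, and for $r=2$ the construction gives a member of Diarra's
six-pole family \cite{Dia}.

Put $e=r+2$. Take generic polynomials $p,q$ of degree $e$ in $x$, and set
$F=p-zq$. The map $p/q$ has $n=2r+2$ critical points $c_i$, with distinct
critical values $a_i$. For $z\ne a_i$ the projective plane curve $y^e=F(x)$
is smooth. For $0<k<e$ let $V_k$ be the eigenspace of its first cohomology
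on which $y\mapsto\zeta y$ acts by $\zeta^k$, where $\zeta=\exp(2\pi i/e)$.
As $z$ varies this is a local system of rank $r$, with scalar monodromy at
infinity.

The projectivisation of $V_k$ is defined on the whole space of unordered
$e$-tuples of distinct points of $\IP^1$, that is, on the complement of the
discriminant in $\IP^e$. Our pencil is a generic line in $\IP^e$, so by
Zariski's theorem it has the same projective monodromy group. This is the
projective image of a specialised Burau representation of the braid group on
$e$ strings. That representation is irreducible and preserves a Hermitian
form of signature $(k-1,e-k-1)$, up to sign. If $2k\ne e$, the half twists
act by complex reflections with eigenvalue $-\zeta^{\pm k}$, of order greater
than two. (For these facts see \cite{McM}.) The local monodromy at each
$a_i$ is the image of a half twist.

Carlson and Toledo \cite[\S7]{CT} show that an irreducible subgroup of
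$\mathrm U(l,l')$, $l+l'>1$, generated by one conjugacy class of complex
reflections of finite order greater than two, is finite or has Zariski dense
image in $\mathrm{PU}(l,l')$. An irreducible finite group preserves no
indefinite Hermitian form. Hence $V_k$ has dense projective monodromy if
$2\le k\le e-2$ and $2k\ne e$. For $e=4$ the system $V_2$ is the cohomology
of the curves $y^2=F$, with projective monodromy group
$\mathrm{PSL}_2(\mathbb Z)$. Thus for all $r\ge 2$ the system $V_2$ has dense
projective monodromy and $2r+2$ non-scalar local monodromies.

Up to M\"obius transformations of $x$, the simply branched rational maps of
degree $e$ form a finite covering of the space of configurations of their
critical values. Along paths in this covering the projective monodromy of
$V_k$ is constant, so its braid orbit is finite. A projective tuple has only
finitely many lifts to $\SL_r(\IC)$, and one can be chosen with product $1$.
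This proves $n(r)\ge 2r+2$.

For $V_1$ the Riemann--Hilbert problem has a short explicit solution. Write
$p-a_iq=(x-c_i)^2G_i(x)$, and define rank one operators on the space of
polynomials $h$ of degree less than $r$ by
\begin{equation}\label{eq: residues}
B_i\,h=\frac{h(c_i)}{2e\,G_i(c_i)}\,\bigl((x-c_i)G_i'-r\,G_i\bigr).
\end{equation}
If $A_i$ is the trace-free part of the transpose of $B_i$, then
\eqref{eq: system} has the projective monodromy of the dual of $V_1$ (see
appendix \ref{apx: residues}). For $r\ne2,4$ there is a $k$ prime to $e$ with
$2\le k\le e-2$. Then $V_1$ is Galois conjugate to $V_k$, so
\eqref{eq: residues} is an algebraic isomonodromic family with $2r+2$ poles
and dense monodromy. For $r=2$ it is a six-pole family with octahedral
projective monodromy.

\section{Traces of elements of finite order}\label{sn: traces}

Let $\g$ be a simple Lie algebra, $\chi$ the character of the adjoint
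representation, and $m_k$ the dimension of the space of invariants in
$\g^{\otimes k}$. We write $\IE_\si$ for the average over Galois conjugates.
Siegel \cite{Sie} proved that $\IE_\si\,\si(\beta)\ge3/2$ for every totally
positive algebraic integer $\beta\ne1$.

\begin{lem}\label{lem: moments}
There is an absolute integer $t\ge 1$ such that, for every simple $\g$ and
every random element $P$ of $\Inn(\g)$ taking finitely many values, all of
finite order, there is a $k$ with $1\le k\le t$ and
$$\bigl|\,\IE\,\IE_\si\,\si(\chi(P))^k-m_k\bigr|\ge 1/t.$$
\end{lem}

\begin{proof}
Otherwise choose a counterexample $(\g_t,P_t)$ for each $t$, and let $\nu_t$
be the law of a random conjugate of $\chi(P_t)$. These numbers are totally
real algebraic integers, since the eigenvalues of $P_t$ are roots of unity
and are stable under inversion. Pass to a subsequence along which $\g_t$ is
constant, or lies in one classical series and has rank tending to infinity.

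We claim that the $m_k$ then converge to the moments of a law $\nu$ which
has no atoms and is determined by its moments. In the first case $\nu$ is
the law of $\chi$ on the compact form, where $\chi$ is bounded, non-constant
and real analytic. In the second case $\chi$ is $|\tr u|^2-1$ or
$((\tr u)^2\pm\tr u^2)/2$, for $u$ Haar distributed in a compact classical
group. By Diaconis and Shahshahani \cite{DS} the joint moments of $\tr u$
and $\tr u^2$ tend to those of independent non-degenerate Gaussians (complex
in the unitary case). So $\nu$ is the law of a non-constant quadratic
polynomial in Gaussians. It has no atoms and has exponential tails, which
proves the claim.

Hence $\nu_t\to\nu$ weakly, and $\nu_t(\{0,\pm1\})\to0$. By Siegel's theorem,
applied to $\chi(P_t)^2$, the second moment of $\nu_t$ is at least
$\frac32\bigl(1-\nu_t(\{0,\pm1\})\bigr)$. But it tends to $m_2=1$.
\end{proof}

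Fix this $t$. Let $W_k$ be the sum of the non-trivial irreducible submodules
of $\g^{\otimes k}$, so that $W_k$ has character $\chi^k-m_k$, and put
$$W(\g)=W_1\oplus\cdots\oplus W_t.$$
Taking $P$ uniform on a finite subgroup of $\Inn(\g)$, we see that every such
subgroup fixes a non-zero vector of $W(\g)$. If $\s$ is semisimple with
simple factors $\g_i$, put $W(\s)=\bigoplus W(\g_i)$. This is an
$\Aut(\s)$-module containing $\s$, of dimension at most $t(\dim\s)^t$. It
turns density into a linear condition, in the spirit of Larsen's alternative
\cite{Lar}.

\begin{lem}\label{lem: span}
If the linear span in $\End W(\s)$ of a subgroup $H\subset\Aut(\s)$ contains
$\Inn(\s)$, then so does the Zariski closure of $H$.
\end{lem}

\begin{proof}
Every $H$-stable subspace of $W(\s)$ is $\Inn(\s)$-stable. In particular the
Lie algebra of the closure of $H$ is an ideal of $\s$. Suppose it misses a
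simple factor $\g$. Then the stabiliser of $\g$ in $H$ acts on $\g$ through
a finite group $\Phi$. Any $\Phi$-stable subspace $U\subset W(\g)$ is
$\Inn(\g)$-stable, because the span of its $H$-translates meets $W(\g)$ in
$U$. Apply this to the fixed space of $\Phi\cap\Inn(\g)$, which is non-zero.
The simple group $\Inn(\g)$ acts faithfully on it, so $\Phi\cap\Inn(\g)=1$
and $\Phi$ embeds in the symmetric group $S_3$. But $\Phi$ must act
irreducibly on $\g$, and $\dim\g\ge3$.
\end{proof}

\section{Cutting up the surface}\label{sn: cut}

In this section $\Sigma$ has genus $g$, punctures $y_1,\ldots,y_n$, and one
boundary circle carrying the base point. An arc $c$ from the base point to a
puncture defines a loop $[c]$, which goes along $c$, round the puncture and
back. A \emph{system} is a set of simple arcs, one to each puncture, meeting
only at the base point.

\begin{lem}\label{lem: arcs}
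For any subgroup $H\subset\pi_1(\Sigma)$ there is a system such that each of
its loops either lies outside $H$ or has all its conjugates in $H$.
\end{lem}

\begin{proof}
Choose a system with the largest possible number $l$ of loops outside $H$,
and suppose that its loop round $y_n$, say, is in $H$. Call a set of disjoint
simple arcs $c_1,\ldots,c_{n-1}$ to $y_1,\ldots,y_{n-1}$ \emph{optimal} if
$l$ of their loops are outside $H$. Optimal sets exist. We will show that
$[c]\in H$ for every optimal set and every arc $c$ to $y_n$ in general
position, by induction on the number of crossings of $c$ with itself and
with the $c_i$. If there are none, this follows from the maximality of $l$.

Otherwise let $v$ be the last crossing along $c$, and $c^+$ the part of $c$
after it. The other strand through $v$ belongs to an arc $b$, which is some
$c_i$ or $c$ itself. Let $c'$ follow $b$ from the base point until it first
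reaches $v$, and then follow $c^+$. If $b=c_i$, draw $c'$ just beside $c_i$,
so that it has no crossings. If $b=c$, then $c'$ has fewer crossings than
$c$. In both cases $[c']\in H$.

Now push the strand of $b$ along $c^+$ and over $y_n$. This removes the
crossing $v$, creates no others, and conjugates $[b]$ by $[c']^{\pm1}$. So it
does not affect whether $[b]$ lies in $H$. In particular the set of $c_i$
remains optimal, and the inductive hypothesis gives $[c]\in H$.
\end{proof}

The loops of a system, in their order at the base point, extend by $2g$
handle generators to a standard basis of the free group $\pi_1(\Sigma)$. A
representation is then given by its \emph{data} $(T;E)$, where $T$ is the
tuple of local monodromies and $E$ consists of the images of the handle
generators. A move \eqref{eq: move} on $T$ gives the data for another
standard basis. Deleting the first entry of $T$ gives the data for a
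subsurface with one puncture fewer. If $g=0$, the tuples $T$ which occur form
a single braid orbit.

\begin{lem}\label{lem: remove}
Let $\rho:\pi_1(\Sigma)\to\Aut(\s)$ be irreducible on $\s$, with all local
monodromies non-trivial. Suppose the algebra $\cA\subset\End W(\s)$ spanned
by its image contains $\Inn(\s)$, and put $d=\dim\cA$.

1) If $n>d$ and $\cB\subset\cA$ is a subalgebra not containing $\Inn(\s)$,
then $\rho$ has data $(b,T';E)$ such that $b\notin\cB$ and $(T';E)$ generates
$\cA$.

2) If $n\ge(m+1)d$, then $\rho$ has data $(T;E)$ such that $T$ begins with
$m$ consecutive dense blocks.
\end{lem}

\begin{proof}
1) The Zariski closure of the image contains $\Inn(\s)$, by Lemma
\ref{lem: span}, and permutes the simple factors transitively. A non-trivial
closed normal subgroup of it does not centralise $\Inn(\s)$. So it contains
one simple factor of $\Inn(\s)$, and hence all of them. Thus no local
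monodromy has all its conjugates in $\cB$. By Lemma \ref{lem: arcs}, with
$H=\rho^{-1}(\cB)$, there are data $(b_1,\ldots,b_n;E)$ with every
$b_j\notin\cB$.

For each $j$ we have $(b_1,\ldots,b_n)\sim(b_j,T_j)$, where
$$T_j=(b_j^{-1}b_1b_j,\ \ldots,\ b_j^{-1}b_{j-1}b_j,\ b_{j+1},\ \ldots,\ b_n).$$
Any tuple generates the same group as its starred entries
$b_i^*=(b_{i+1}\cdots b_n)^{-1}b_i\,(b_{i+1}\cdots b_n)$, and direct
substitution shows that the starred entries of $T_j$ are the $b_i^*$ with
$i\ne j$. Now $\cA$ is generated by $E$ and at most $d$ of the $b_i^*$. Take
$j$ to be any other index.

2) Apply 1) repeatedly to the remaining subsurface, taking for $\cB$ the
algebra generated by the block under construction. Each new entry increases
$\dim\cB$. After fewer than $d$ entries $\cB$ contains $\Inn(\s)$, so the
block is dense by Lemma \ref{lem: span}, and we start the next one.
\end{proof}

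\begin{lem}\label{lem: escape}
Let $U$ be an algebraic representation of $\Aut(\s)$. If a tuple consists of
$(\dim U)^2$ dense blocks, then the span of its subproducts in $\End U$
contains $\Inn(\s)$.
\end{lem}

\begin{proof}
Let $E_k$ be the span of the subproducts of the first $k$ blocks, with
$E_0=\IC$. Then $E_k=E_{k-1}$ for some $k\le(\dim U)^2$. This space contains
$1$ and is stable under right multiplication by the entries of the $k$th
block, and so by $\Inn(\s)$.
\end{proof}

\section{Averaging along a braid orbit}\label{sn: avg}

Now let $\g$ be simple and put $G=\Inn(\g)$, $W=W(\g)$ and $w=\dim W$. Let
$\cA\subset\End W$ be the span of $G$, of dimension $d\le w^2$. It is a
direct sum of matrix algebras, none of which is one-dimensional. The main
step is the following.

\begin{prop}\label{prop: key}
Let $\alpha_1,\ldots,\alpha_d\in G$ and $\gamma_1,\ldots,\gamma_d\in G$ be
two bases of $\cA$. Let $B$ be a dense tuple of non-trivial elements of $G$,
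and let $\cP$ be the set of subproducts of tuples equivalent to $B$. Suppose
that $P$ and $\alpha_iP\gamma_j$ have finite order for all $P\in\cP$ and all
$i,j$. Then $B$ has length $O(w^{120})$.
\end{prop}

\begin{proof}
Put $N=C_0w^2$, where $C_0$ is a sufficiently large absolute integer, and
$$\lambda=\delta=N^{-10},\qquad m=N^{60}.$$
Suppose that $B$ has more than $m+d$ entries. We will construct a random
element of $\cP$ which contradicts Lemma \ref{lem: moments}.

\medskip\noindent
\emph{Step 1: integrality.}
As in Burnside's classical argument, we use traces as coordinates. For
$X\in\cA$ let $[X]$ be the $d\times d$ matrix $(\tr_W(\alpha_iX\gamma_j))$.
The trace form on $\cA$ is non-degenerate, so $\Delta=\det[1]\ne0$, and
$$L(X)=[1]^{-1}[X]$$
is the matrix of left multiplication by $X$ in the basis $(\gamma_j)$. Thus
$L$ is an algebra homomorphism, $L(G)\subset\SL_d(\IC)$, and $L(X)$ has the
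same set of eigenvalues as $X$ has on $W$.

For $P\in\cP$ the entries of $[P]$ are algebraic integers whose conjugates
have modulus at most $w$. They all lie in the number field generated by the
entries of $[1]$ and of $[b]$, for $b$ in $B$. Hence $\cP$ is finite. Choose
a cyclotomic field $K$ containing the eigenvalues of all the $P$ and
$\alpha_iP\gamma_j$, and let $\si$ run over $\mathrm{Gal}(K/\IQ)$.

We have $\|[P]^\si\|\le N^2$ and $\det[P]=\Delta$. So
$|\Delta^\si|\le N^{2d}$ and $\|L(P^{\pm1})^\si\|\le N^{2d}/|\Delta^\si|$.
Put $R_\si=\log(N^{2d+1}/|\Delta^\si|)$. Every non-zero algebraic integer
$\beta$ has $\IE_\si\log|\beta^\si|\ge0$, and so
\begin{equation}\label{eq: R}
R_\si\ge1,\qquad \IE_\si R_\si\le N^2,\qquad
1+\|L(P^{\pm1})^\si\|\le e^{R_\si}\quad(P\in\cP).
\end{equation}
Also, let $v_1,\ldots,v_d$ be linearly independent, each a column of some
$L(a)-1$ with $a\in\cP$. Then $\Delta\det(v_1,\ldots,v_d)$ is a non-zero
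algebraic integer, whence
\begin{equation}\label{eq: det}
\IE_\si\log|\det(v_1,\ldots,v_d)^\si|\ge-2d\log N.
\end{equation}

\medskip\noindent
\emph{Step 2: a convex function.}
Let $\cX$ be the space of positive definite Hermitian forms on $\IC^d$ of
determinant one, and $o$ the standard form. Let $\dist(x,y)^2$ be the sum of
the squared logarithms of the eigenvalues of $x^{-1}y$. Then $\cX$ is
complete, simply connected and non-positively curved, and $\SL_d(\IC)$ acts
isometrically by the rule $|hv|_{hx}=|v|_x$. Squared norms for $x$ and for
$y$ differ by a factor of at most $e^{\dist(x,y)}$.

The geodesics through $x$ are $s\mapsto\langle e^{sZ}\cdot,\cdot\rangle_x$,
with $Z$ self-adjoint and trace-free. It follows that $x\mapsto\log|v|_x^2$
is convex, with gradient $\Pi_{v,x}-1/d$, where $\Pi_{v,x}$ is the
$x$-orthogonal projection onto $\IC v$. (Minimising sums of these functions
is a standard way to spread vectors out evenly, cf.\ \cite{KN,For}.)

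We will use one copy of $\cX$ for each $\si$, rather as in Breuillard's work
on heights \cite{Bre}. Give the product the metric
$$\Dist(x,y)^2=\IE_\si\bigl(\dist(x_\si,y_\si)^2/R_\si\bigr).$$
An element $P$ of the group generated by $B$ acts on the product through the
matrices $L(P)^\si$. By \eqref{eq: R}, for $P\in\cP$,
\begin{equation}\label{eq: Po}
\dist(o,L(P)^\si o)\le 2\sqrt d\,R_\si\le NR_\si,\qquad
\Dist(o,Po)\le N^2 .
\end{equation}

A \emph{tail} is a dense tuple $T$ of length greater than $d$ such that
$B\sim(S_0,T)$ for some $S_0$. Call a triple $(P,a,v)$ \emph{admissible} for
$T$ if $T\sim(S,a,T')$, where $T'$ is dense and the possibly empty block $S$
has product $P$, and $v$ is a non-zero column of $L(a)-1$. Then $P,a\in\cP$,
so there are finitely many such triples. Define
$$\psi_{P,v}(x)=\IE_\si\log|(L(P)v)^\si|^2_{x_\si}+\lambda\Dist(x,Po)^2,
\qquad \Psi_T=\max\psi_{P,v},$$
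the maximum being over admissible triples.

We claim that the vectors $v$ in admissible triples $(1,a,v)$ span $\IC^d$.
Identifying $\IC^d$ with $\cA$, their span is the right ideal
$J=\sum(a-1)\cA$. The subalgebra $\IC+J$ contains every $a$ such that
$T\sim(a,T')$ with $T'$ dense. By Lemmas \ref{lem: remove} and
\ref{lem: span} it is therefore all of $\cA$. So $J$ is a two-sided ideal of
codimension at most one, and this forces $J=\cA$.

Choose a basis from among these vectors and average the corresponding
functions $\psi_{1,v}$. Hadamard's inequality and \eqref{eq: det} give
$$\Psi_T(x)\ge-4\log N+\lambda\Dist(x,o)^2 .$$
On the other hand $\Psi_T(o)\le4N^2+\lambda N^4\le5N^2$, by \eqref{eq: R} and
\eqref{eq: Po}. Each $\psi_{P,v}$ has second derivative at least $2\lambda$
along unit speed geodesics. Hence $\Psi_T$ attains its minimum $V(T)$ at a
unique point $x(T)$, and
\begin{gather}
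-N^2\le V(T)\le5N^2,\qquad \lambda\Dist(x(T),o)^2\le6N^2,\label{eq: V}\\
\Psi_T(y)\ge V(T)+\lambda\Dist(y,x(T))^2\quad\text{for all }y.
\label{eq: convex}
\end{gather}

Now suppose $T\sim(g,T^+)$, where $T^+$ is also a tail, and let $(P,a,v)$ be
admissible for $T^+$, with $T^+\sim(S,a,T')$. Then
$$T\sim(g,S,a,T')\sim(S,a,T',g')$$
for some $g'$, so both $(gP,a,v)$ and $(P,a,v)$ are admissible for $T$. Since
$\psi_{gP,v}(x)=\psi_{P,v}(g^{-1}x)$, both $\Psi_{T^+}(x)$ and
$\Psi_{T^+}(g^{-1}x)$ are at most $\Psi_T(x)$. So \eqref{eq: convex} gives
\begin{equation}\label{eq: drop}
\lambda\Dist(y,x(T^+))^2\le V(T)-V(T^+)\qquad
\text{for } y=x(T)\text{ and }y=g^{-1}x(T).
\end{equation}
In other words, unless the minimum drops, $g$ almost preserves the forms
$x(T)$.

\medskip\noindent
\emph{Step 3: choosing the entries.}
At a minimum of the maximum of finitely many smooth functions, some convex
combination of their gradients vanishes. Fix such a combination for each
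tail $T$, and regard it as a probability distribution on the admissible
triples. Note that it does not depend on $\si$. Write $x=x(T)$ and
$u=L(P)v$. The vanishing of the $\si$-component, with \eqref{eq: Po}, gives
\begin{equation}\label{eq: iso}
\bigl\|\,\IE\,\Pi_{u^\si,x_\si}-1/d\,\bigr\|\le\theta_\si:=
\frac{2\lambda}{R_\si}\bigl(\dist(x_\si,o)+NR_\si\bigr).
\end{equation}
Since $R_\si\ge1$, Cauchy--Schwarz and \eqref{eq: V} give
$\IE_\si\theta_\si\le2\lambda(\Dist(x,o)+N)\le7N^{-4}$.

Put $T_0=B$. Given $T_k$, with $k<m$, draw an admissible triple from this
distribution, with $T_k\sim(S,a,T')$ say, and put
$$g_k=PaP^{-1},\qquad u_k=L(P)v,\qquad T_{k+1}=(S,T').$$
Then $T_k\sim(g_k,T_{k+1})$, the tuple $T_{k+1}$ is a tail, and $u_k$ lies in
the image of $L(g_k)-1$. In the end $B\sim(g_0,\ldots,g_{m-1},T_m)$. Let
$Q\in\cP$ be the subproduct obtained by keeping each $g_k$ independently with
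probability $1/2$. Given the $g_k$, its mean is
$$X=\frac{1+g_0}{2}\cdots\frac{1+g_{m-1}}{2}\in\cA .$$

\medskip\noindent
\emph{Step 4: $X$ is small.}
Choose $\si$ uniformly and independently of Step 3. Write
$h_k=L(g_k)^\si$ and $x_k=x(T_k)_\si$, and put
$$\eta_k=\dist(x_k,x_{k+1})+\dist(h_k^{-1}x_k,x_{k+1}).$$
By Cauchy--Schwarz and \eqref{eq: R} we have $\IE_\si\dist\le N\Dist$. So
\eqref{eq: drop} and \eqref{eq: V} give
$$\IE_\si\sum_k\eta_k\le2N\sum_k\sqrt{\frac{V(T_k)-V(T_{k+1})}{\lambda}}
\le2N\sqrt{\frac{6N^2m}{\lambda}}\le5N^{37}.$$
Thus $\sum\eta_k\le N^{38}$, except with probability $O(1/N)$.

Let $\xi_0$ be a member of an $x_0$-orthonormal basis of row vectors, and put
$\xi_{k+1}=\xi_k(1+h_k)/2$, so that $\xi_m=\xi_0L(X)^\si$. Let $\hat\xi_k$
and $\hat u_k$ be $\xi_k$ and $u_k^\si$ scaled to have $x_k$-norm one. (If
$\xi_k=0$, use the first coordinate row in its place.) Let $I_k=1$ if all
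eigenvalues of $h_k$ other than $1$ are at distance at least $\delta$ from
$1$, and let $I_k=0$ otherwise. Put
$$Z_k=|\hat\xi_k(\hat u_k)|^2,\qquad Y_k=I_kZ_k .$$
As $\dist(x_k,h_k^{-1}x_k)\le\eta_k$, Lemma \ref{lem: contract} of appendix
\ref{apx: estimates} applies to $h_k$ and the form $x_k$. Changing from $x_k$
to $x_{k+1}$ costs a further factor $e^{\eta_k}$, so
\begin{equation}\label{eq: step}
|\xi_{k+1}|^2_{x_{k+1}}\le|\xi_k|^2_{x_k}\exp(3\eta_k-\delta^2Y_k/32).
\end{equation}

By \eqref{eq: iso}, the conditional mean of $Z_k$, given $\si$ and the
earlier draws, differs from $1/d$ by an error of mean modulus at most
$7N^{-4}$. The deviations of the $Z_k$ from their conditional means are
orthogonal and bounded by $1$, so their sum has mean modulus at most
$\sqrt m$. By Lemma \ref{lem: roots}, $I_k=0$ with probability
$O(d\sqrt\delta)=O(N^{-4})$. Together these give
$$\IE\,\Bigl|\sum_kY_k-m/d\,\Bigr|=O(mN^{-4}).$$
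So $\sum Y_k\ge m/(2d)$, except with probability $O(N^{-3})$.

Now multiply the inequalities \eqref{eq: step} together and return from
$x_m$ to $x_0$. Except with probability $O(1/N)$ we obtain, for all $d$
choices of $\xi_0$,
$$|\xi_0L(X)^\si|^2_{x_0}\le\exp\bigl(4N^{38}-N^{39}/64\bigr)\le N^{-3}.$$
In that event every eigenvalue of $L(X)^\si$ has modulus at most $1/N$, so
$|\si(\tr_{W_j}X)|\le w/N$ for $j=1,\ldots,t$. In any event
$|\si(\tr_{W_j}X)|\le w$, because $X$ is an average of elements of finite
order. Therefore
$$\bigl|\,\IE\,\IE_\si\,\si(\chi(Q))^j-m_j\bigr|
=\bigl|\,\IE\,\IE_\si\,\si(\tr_{W_j}X)\bigr|=O(w/N)\qquad(1\le j\le t).$$
For large $C_0$ this is less than $1/t$, contradicting Lemma
\ref{lem: moments}.
\end{proof}

\section{Infinite monodromy groups}

It remains to bring a general representation into the situation of
Proposition \ref{prop: key}. We begin with simple groups, keeping the
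notation of section \ref{sn: avg}.

\begin{prop}\label{prop: simple}
A dense periodic tuple of non-trivial elements of $G=\Inn(\g)$ has length at
most $w^{O(1)}$.
\end{prop}

\begin{proof}
First suppose $(S,S')$ is periodic with both blocks dense. Then the product
$P$ of $S$ has finite order. Indeed an element conjugating $(S,S')$ to
$(P^kSP^{-k},S')$ centralises $S'$ and so is trivial. Then $P^k$ centralises
$S$ and so is trivial too.

Next consider $w^2+1$ consecutive dense blocks, the first having product
$P_0$. By Lemma \ref{lem: escape}, the elements $P_0P$, where $P$ is a
subproduct of the other blocks, span $\cA$. So these blocks contain a dense
subsequence whose product avoids any prescribed proper subspace of $\cA$.

Choose $l=O(w^{120})$ larger than $d$ and than the bound in Proposition
\ref{prop: key}. Suppose our tuple has at least
$d\bigl((l+2d)(w^2+1)+2\bigr)$ entries. By part 2) of Lemma
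\ref{lem: remove} and the previous paragraph, an equivalent tuple has a
subsequence $(S_1,\ldots,S_{l+2d},S')$ of dense blocks such that the products
of the $S_i$ form a tuple
$$(\alpha_1,\ldots,\alpha_d,\ b_1,\ldots,b_l,\ \gamma_1,\ldots,\gamma_d)$$
in which no $b_i$ is trivial and each of $(\alpha_i)$, $(\gamma_i)$ and
$(b_1,\ldots,b_d)$ is a basis of $\cA$. By Lemma \ref{lem: span},
$B=(b_1,\ldots,b_l)$ is dense.

Braid moves on $B$ lift to moves which permute and conjugate whole blocks.
So each $\alpha_iP\gamma_j$ with $P\in\cP$, and each non-trivial $P\in\cP$,
is the product of a dense block $S$ for which $(S,S')$ is periodic. These
elements therefore have finite order, and this contradicts Proposition
\ref{prop: key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $\tau$ be a Dehn twist, acting on the based fundamental group, and
suppose $\rho\circ\tau^k=h\rho h^{-1}$. Then $h$ normalises the image of
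$\rho$ and so acts on $\s$. Moreover $\rho\circ\tau^{jk}=h^j\rho h^{-j}$, and
for suitable $j\ge1$ the element $h^j$ acts by an inner automorphism of $\s$.

Under $\pi_1(\Sigma)$ the algebra $\s$ is a sum of at most $r^2$ irreducible
ideals, each of dimension at most $r^2$. We may treat these separately. So
we may suppose that $\rho$ takes values in $\Aut(\s)$, that it is irreducible
on $\s$, and that its class has finite orbit under each Dehn twist. The
closure of its image contains $\Inn(\s)$. Put $D=\dim\s$. Remove from
$\Sigma$ a disc containing exactly the punctures with trivial monodromy; this
does not change the image. We have to show that the number $n$ of remaining
punctures is at most $D^{O(1)}$. Recall that $\dim W(\s)\le tD^t=D^{O(1)}$.

Fix a simple factor $\g$ of $\s$, and let $W$ and $\cA$ be as in section
\ref{sn: avg}. Let $\Lambda\subset\Aut(\s)$ be the subgroup preserving $\g$
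and acting on it by inner automorphisms. Its index is at most $2D$. Let $U$
be the representation of $\Aut(\s)$ induced from the $\Lambda$-module $W$, so
that $\dim U\le2Dw$. If $f$ is a non-zero linear form on $\cA$, then the
function equal to $f(P|_W)$ for $P\in\Lambda$, and to $0$ otherwise, is a
matrix coefficient of $U$. It does not vanish identically on $\Inn(\s)$. By
Lemma \ref{lem: escape}, any $(\dim U)^2$ dense blocks thus have a subproduct
which lies in $\Lambda$ and whose image in $\cA$ avoids a prescribed proper
subspace.

Choose $l=D^{O(1)}$ larger than $d$ and than the bound in Proposition
\ref{prop: simple}, and suppose
$$n\ge\bigl(l(\dim U)^2+1\bigr)(\dim W(\s))^2 .$$
By part 2) of Lemma \ref{lem: remove}, $\rho$ has data $(T;E)$ in which $T$
begins with $l(\dim U)^2$ dense blocks. The hypothesis on Dehn twists says
that $T$ is periodic. Taking one subproduct from each group of $(\dim U)^2$
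blocks, we get a periodic tuple $(b_1,\ldots,b_l)$ in $\Lambda$ whose images
in $\Inn(\g)$ are non-trivial, the first $d$ of them forming a basis of
$\cA$. By Lemma \ref{lem: span} the tuple of images is dense. It is also
periodic, since by the first paragraph the conjugating elements can be taken
in $\Inn(\s)\subset\Lambda$. This contradicts Proposition \ref{prop: simple}.
\end{proof}

Together with section \ref{sn: examples} this also proves Theorem
\ref{thm: sphere}. It leaves open whether $n(r)=2r+2$. The first case to
decide is whether a rank three system with dense monodromy and nine poles
can have an algebraic isomonodromic deformation.

\appendix

\section{}\label{apx: residues}

Here we verify the formula \eqref{eq: residues}. Put $\mu=1-1/e$. The forms
$hF^{-\mu}dx$ with $\deg h<r$ are holomorphic on the curve $y^e=F$. They lie
in $V_1$, and by dimension they fill it. Put $F_i=p-a_iq$ and
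$\omega=p'q-pq'$, where a prime denotes $\partial/\partial x$. Then
$$F_iF'-F_i'F=(z-a_i)\,\omega,\qquad
\frac{hq}{\omega}=\sum_i\frac{\kappa_i}{x-c_i},\qquad
\kappa_i=\frac{h(c_i)}{2G_i(c_i)} .$$
The second identity holds because $\deg hq<\deg\omega$ and
$\omega'(c_i)=2G_i(c_i)q(c_i)$. Set
$H=-\sum\kappa_i(x-c_i)G_i/(z-a_i)$. The two identities give
$$-HF'=hq+F\sum_i\frac{\kappa_i\bigl(2G_i+(x-c_i)G_i'\bigr)}{z-a_i},$$
and hence $H'F-\mu HF'=\mu hq-F\sum_i B_ih/(z-a_i)$. That is,
$$\frac{\partial}{\partial z}\bigl(hF^{-\mu}\bigr)
=\sum_i\frac{(B_ih)\,F^{-\mu}}{z-a_i}
+\frac{\partial}{\partial x}\bigl(HF^{-\mu}\bigr).$$
So the periods give a fundamental solution of the Fuchsian system whose
residues are the transposes of the $B_i$. After multiplication by $z^\mu$
this solution is holomorphic and invertible at $z=\infty$, where it becomes
the period matrix of $y^e=-q$. Hence $\sum B_i=-\mu$ is scalar, and the
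trace-free parts sum to zero.

\section{}\label{apx: estimates}

These are the two elementary estimates used in section \ref{sn: avg}.

\begin{lem}\label{lem: contract}
Let $h$ be an operator of finite order on a Hermitian space of dimension $d$,
with squared singular values in $[e^{-\eta},e^\eta]$, and let $\xi$ be a unit
covector. Then $|\xi(1+h)/2|^2\le e^\eta$. Suppose also that all eigenvalues
of $h$ other than $1$ are at distance at least $\delta$ from $1$, where
$0<\delta\le1/d$. Then for every unit vector $u$ in the image of $h-1$,
$$|\xi(1+h)/2|^2\le\exp\bigl(2\eta-\delta^2|\xi(u)|^2/32\bigr).$$
\end{lem}

\begin{proof}
The parallelogram law gives $|\xi(1+h)/2|^2\le e^\eta-|\xi(h-1)|^2/4$. This
proves the first claim, and also the second if $\eta\ge\delta^2/32$.

Suppose $\eta<\delta^2/32$, and let $U$ be the image of $h-1$. In a suitable
orthonormal basis $h|_U=h_0+h_1$, with $h_0$ diagonal and $h_1$ strictly
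upper triangular. The diagonal entries of $h_0$ have modulus one and are at
distance at least $\delta$ from $1$. The squared singular values $e^{s_i}$ of
$h|_U$ satisfy $|s_i|\le\eta$ and $\sum s_i=0$. So the squared
Hilbert--Schmidt norm of $h_1$ is
$$\sum(e^{s_i}-1-s_i)\le d\eta^2\le\delta^2/4 .$$
Hence $u=(h-1)u'$ with $|u'|\le2/\delta$, and
$|\xi(h-1)|\ge\delta|\xi(u)|/2$. As $e^\eta\le2$, we conclude that
$|\xi(1+h)/2|^2\le e^\eta\bigl(1-\delta^2|\xi(u)|^2/32\bigr)$.
\end{proof}

\begin{lem}\label{lem: roots}
If $\zeta\ne1$ is a root of unity and $0<\delta<1$, then the proportion of
its conjugates at distance less than $\delta$ from $1$ is $O(\sqrt\delta)$.
\end{lem}

\begin{proof}
Let $\zeta$ have order $q$, and let $q$ have $k$ distinct prime factors. The
conjugates in question are of the form $\exp(\pm2\pi ij/q)$ with $j$ prime to
$q$ and $0<j<\delta q/4$. There are none unless $q>4/\delta$. By
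inclusion--exclusion there are at most $\delta\varphi(q)/4+2^k$ such $j$, and
$2^k/\varphi(q)=O(q^{-1/2})$.
\end{proof}

\end{document}
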